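\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
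\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Linear free divisors, Hopf algebras and Stokes matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach to every reductive linear free divisor in $\CC^n$ a finite-dimensional graded
braided Hopf algebra of top degree $n$. We prove that its Hilbert series gives the monodromy
and the Stokes matrix of the Gau\ss-Manin system of a generic linear function on the Milnor
fibre. Besides exterior algebras, one obtains Nichols algebras of Cartan type and those of the
transpositions in $S_3$, $S_4$ and $S_5$. In particular, the finite dimension of the latter
has a geometric explanation.
\end{abstract}

\tableofcontents

\renewcommand{\thefootnote}{}
\footnote{\noindent 2020 \emph{Mathematics Subject Classification.}
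Primary: 32S40, 16T05. Secondary: 14J33, 34M40, 53D45.\\
Keywords: Linear free divisors, prehomogeneous vector spaces, quasimaps, Nichols algebras,
$b$-function, Stokes matrices, Frobenius manifolds.}

\section{Introduction}

This paper is concerned with the mirror partner of a reductive linear free divisor
$D=h^{-1}(0)\subset V=\CC^n$. De Gregorio, Mond and Sevenheck showed in \cite{GMS} that a
generic linear function $f$ on the Milnor fibre $D_t=h^{-1}(t)$ gives rise to a semi-simple
Frobenius manifold of dimension $n$. For the normal crossing divisor this is the quantum
cohomology of $\PP^{n-1}$. In that case the Stokes matrix was found by Guzzetti (\cite{Gu}), and
it is the Euler matrix of an exceptional collection, as predicted by Dubrovin (\cite{Du}). The
entries of its inverse are the numbers $(-1)^d\binom nd$. They come from a
finite-dimensional Hopf superalgebra, the exterior algebra on $n$ generators, from which the
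derived category of $\PP^{n-1}$ can be recovered. The computation of the Stokes matrices for
other divisors is the last of the problems proposed in \cite{GMS}. Sevenheck later expressed the
Gau\ss-Manin system in terms of the $b$-function of $h$ (\cite{Se1}, \cite{Se2}). This gives
numbers whenever the $b$-function is known, but it does not say what they count, or what should
replace $\PP^{n-1}$.

We answer these questions at the level of Stokes data, for all reductive linear free divisors and
without any classification. Let $G$ be the group of $D$ and $\Gamma$ its finite generic
stabiliser. We consider the manifold $Q_d$ of framed holomorphic maps from $\CC$ to the stack
$[V/G]$ which meet $D$ in $d$ points, and the subset $Q_d(\RR)$ where all these points are real.
Put
\[
  \fA_d:=H^*_c(Q_d(\RR),\CC),\qquad P(u):=\sum_{d\ge0}\chi(\fA_d)\,u^d,
\]
where $\chi$ is the Euler characteristic. We show that $\fA=\bigoplus_d\fA_d$ is a braided Hopf
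algebra over $\Gamma$, that $\fA_d=0$ for $d>n$, and that $\fA_n$ is a line. Our main result is
that the monodromy $T$ of the Gau\ss-Manin system around $t=0$ and the Stokes matrix $S$ satisfy
\[
  \det(1-uT)=P(u),\qquad (S^{-1})_{ij}=\chi(\fA_{j-i}),\qquad S_{ij}=\chi(Q_{j-i}).
\]
In this sense $D$ is mirror to a non-commutative projective space, in which $\fA$ takes the place
of the exterior algebra. It also follows that the roots of the $b$-function modulo $\ZZ$, with
their multiplicities, are given by the Euler characteristics of the spaces $Q_d$.

The closest earlier work is that of Chang (\cite{Ch}). He constructed the spaces $Q_d$ for the three
prehomogeneous spaces which parametrise rings of rank $m=3,4,5$, and related them to Igusa zeta
functions and to the cohomology of the Nichols algebra $\fB_m$ of transpositions in $S_m$. He
points out, as an unexplained coincidence, that $\fB_m$ is finite-dimensional in these three
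cases. (The closely related Fomin--Kirillov algebras of \cite{FK} are now known to be
infinite-dimensional for $m\ge6$, see \cite{AAHLRV}.) We prove that the prehomogeneous space forces
this finiteness, and that its dimension $4$, $12$ or $40$ bounds the top degree. For $m=5$ the only
published proofs we know of use a computer.

Several ideas are borrowed. The passage from real configurations to braided Hopf algebras is due to
Kapranov and Schechtman (\cite{KSch}, see also \cite{ETW}), who also compare real configurations
with the vanishing cycles of a sum of squares. The interpretation of the map $j_!\to Rj_*$ as a
Shapovalov form, which lies behind section \ref{sec:Stokes}, can be found in \cite{BFS}. The trace
formula we use is a version of Radford's (\cite{Ra2}).

The paper is organised as follows. In section \ref{sec:quasimaps} we introduce the spaces $Q_d$ and
make the two observations on which everything depends: the triple $(V,f,h)$ is a chart of $Q_n$,
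and the dual divisor prevents certain critical points from occurring in degree $d>n$. In section
\ref{sec:Hopf} we construct the Hopf algebra and prove its finiteness. Section \ref{sec:Stokes}
contains the computation of the monodromy and of the Stokes matrix. In section \ref{sec:examples}
we discuss Nichols algebras, treat three classes of examples and indicate what remains open.

\section{Quasimaps and linear free divisors}
\label{sec:quasimaps}

\subsection{Definitions and first properties}

Let $D\subset V=\CC^n$, $n\ge2$, be a reductive linear free divisor with reduced equation $h$. We
write $G$ for the identity component of the group of linear automorphisms of $D$, and $\fg$ for its
Lie algebra. The following facts are taken from \cite[sections 2.1, 3.2 and 3.3]{GMS} and
\cite[\S4]{SK}.
\begin{enumerate}
\item[(F1)] The group $G$ is reductive of dimension $n$, and $h$ is a semi-invariant of degree $n$.
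The determinant of $\fg\to V$, $A\mapsto Ax$, is a non-zero constant times $h(x)$. The complement
$V\ssm D$ is a single orbit.
\item[(F2)] The map $\omega:=dh/h$ is an equivariant isomorphism from $V\ssm D$ onto the complement
of the dual divisor $D^\vee\subset V^\vee$. There is an equation $h^*$ of $D^\vee$, of degree $n$,
with $h^*(\omega(x))\,h(x)=1$.
\item[(F3)] Let $f=\omega(v)$ be any linear form outside $D^\vee$, and scale $h$ so that $h(v)=1$.
For $t\ne0$ the function $f_{|D_t}$ is $M$-tame. Its critical points are the $n$ points $sv$ with
$s^n=t$. They are non-degenerate, with critical values $ns$.
\end{enumerate}
We fix $f$ and $v$ as in (F3), and denote by $\Gamma$ the stabiliser of $v$, which is finite.

\begin{definition}
A \emph{quasimap} of degree $d$ is a holomorphic principal $G$-bundle $\cP$ on $\CC$ together with
a section $x$ of the associated bundle $V_\cP$, such that $h(x)$ has exactly $d$ zeros
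$z_1,\ldots,z_d$, counted with multiplicity. Away from this divisor, the frames in which $x$ equals
$v$ form a principal $\Gamma$-bundle, called the \emph{covering} of the quasimap. A \emph{right}
(resp.\ \emph{left}) \emph{framing} is a section of the covering over $\re z\gg0$ (resp.\ $\re z\ll0$).

Let $Q_d$ be the set of isomorphism classes of quasimaps of degree $d$ with a right framing, and
$\hQ_d$ the set of those with both framings.
\end{definition}

The divisor defines a map $\pi:Q_d\to\Sym^d\CC$. We regard
\[
  e_1=\sum z_i,\qquad p_2=\sum z_i^2,\qquad e_d=\prod z_i
\]
as functions on $Q_d$. Given $q\in\hQ_d$, continue the right framing to the left, passing above
(resp.\ below) the divisor. The result is the left framing multiplied by an element $g_+(q)$
(resp.\ $g_-(q)$) of $\Gamma$. Either of $g_\pm$, together with the forgetful map
$\kappa:\hQ_d\to Q_d$, identifies $\hQ_d$ with $Q_d\times\Gamma$.

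Outside its divisor a quasimap is the same thing as its covering. Hence quasimaps can be cut and
glued just like branched coverings.

\begin{proposition}\label{prop:moduli}
\begin{enumerate}
\item $Q_d$ is the complex manifold underlying a smooth algebraic space of dimension $d$, and $\pi$
is proper. The tangent space at $(\cP,x)$ is the space of sections of the torsion sheaf
$V_\cP/\fg_\cP\,x$.
\item The cohomology sheaves of $R\pi_*\CC$ are locally constant on each stratum of $\Sym^d\CC$
defined by fixing the multiplicities of the divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi_h$ be the character of $h$. The semi-invariants with character $\chi_h^k$ are the multiples
of $h^k$, so the stable and the semi-stable loci for $\chi_h$ are both $V\ssm D$. The affine quotient
of $V$ is a point. In this situation Cheong, Ciocan-Fontanine and Kim prove that the stable quasimaps
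to $[(V\ssm D)/G]$ of genus zero and degree $d$, with one orbifold marking and one component
identified with $\PP^1$, form a proper Deligne--Mumford stack
(\cite[theorem 2.7 and section 2.5.3]{CCK}).

Take the part where the marking lies over $\infty$ and the divisor lies over $\CC$. It is proper over
$\Sym^d\CC$. By stability its curves are irreducible, so they are $\PP^1$ with an orbifold point at
$\infty$. Each of our quasimaps extends uniquely to such a curve, because its covering does, and the
extension is algebraic by GAGA. The choice of a framing defines a finite \'etale cover and removes all
automorphisms. Deformations are governed by the hypercohomology of $\fg_\cP\to V_\cP$. By (F1) this
map is injective, with a cokernel of length $d$. So there are no obstructions, and the first statement
follows.

For the second, surround the points of a divisor by disjoint discs and join these to $+\infty$ by
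disjoint paths. Over the nearby divisors, cutting identifies $Q_d$ with a product of spaces of
quasimaps, one for each disc. Translations act on each factor separately, so $\pi$ is locally trivial
along the stratum.
\end{proof}

\subsection{Polar quasimaps}

For $y\in V$, consider the trivial bundle with the section $x(z)=zv-y$. For large $|z|$ we can write
$x(z)=z\,g(z)v$ with $g(z)\in G$ tending to $1$, and this gives a framing. We obtain a holomorphic map
$\iota:V\to Q_n$, and we put $o:=\iota(0)$.

\begin{lemma}\label{lem:chart}
The map $\iota$ is a local isomorphism at $0$. We have $e_1\circ\iota=f$ and $e_n\circ\iota=h$, and
$p_2\circ\iota$ is a non-degenerate quadratic form.
\end{lemma}

\begin{proof}
The tangent space at $o$ is $V[z]/zV[z]=V$, and $d_0\iota=-\id$. The two equalities follow from
$\prod(z-z_i)=h(zv-y)=z^n-f(y)z^{n-1}+\ldots+(-1)^nh(y)$. Expanding
$\log h(v-sy)=\sum\log(1-sz_i)$ to second order in $s$ shows that $-p_2\circ\iota$ is the Hessian of
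$\log h$ at $v$. This is non-degenerate by (F2).
\end{proof}

We call a point $q=(\cP,x)$ of $\pi^{-1}(0)\subset Q_d$ \emph{polar} if the meromorphic section
$z\,\omega(x)$ of $V^\vee_\cP$ is holomorphic.

\begin{lemma}\label{lem:polar}
\begin{enumerate}
\item There are no polar quasimaps of degree $d>n$, and $o$ is the only one of degree $n$.
\item Suppose that $q\in\pi^{-1}(0)$ is not polar. Then $dp_2(q)\ne0$. Moreover, there is a holomorphic
vector field $\delta$ near $q$ with $\delta(e_d)\in(e_d)$ and $\delta(e_1)(q)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\xi=z\,\omega(x)$ is holomorphic. By (F2),
\[
  h^*(\xi)\,h(x)=z^n,
\]
so $d\le n$. If $d=n$, then $\xi$ avoids $D^\vee$ everywhere. Hence $x/z=\omega^{-1}(\xi)$ is a
holomorphic section which avoids $D$ everywhere. Its covering is trivial, so that $x=zv$ in a suitable
frame. The framings of $zv$ are permuted transitively by its automorphism group $\Gamma$. Thus $q=o$.

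For the second part, trivialise the universal bundle near $(q,0)\in Q_d\times\CC$. By proposition
\ref{prop:moduli}, any $y\in V[z]$ defines a holomorphic vector field $\delta_y$ near $q$. If
$\varphi$ is holomorphic near the divisor, then $\sum\varphi(z_i)$ is the sum of the residues of
$\varphi\,d\log h(x)$ at the points of the divisor. Differentiating and integrating by parts gives
\[
  \delta_y\Bigl(\sum\varphi(z_i)\Bigr)=-\sum\Res\,\langle\omega(x),y\rangle\,d\varphi .
\]
As $q$ is not polar, we can choose $y$ such that
$r:=\Res_0\langle z\,\omega(x),y\rangle\,dz$ is non-zero at $q$. Then $\delta_y(p_2)(q)=-2r$. Put
$\delta:=\delta_{zy}$, so that $\delta(e_1)(q)=-r$. Where $e_d\ne0$ we may take $\varphi=\log z$, and we
find
\[
  \frac{\delta(e_d)}{e_d}=-\frac1{2\pi i}\oint\langle\omega(x),y\rangle\,dz ,
\]
the integral being taken over a fixed small circle. The right hand side is holomorphic in a full
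neighbourhood of $q$.
\end{proof}

\section{The Hopf algebra of a linear free divisor}
\label{sec:Hopf}

\subsection{Homology with supports}

We write $H(-)$ for Borel--Moore homology with complex coefficients, regarded as a super vector space.
It is dual to cohomology with compact supports. It is covariant for proper maps and contravariant for
local homeomorphisms, and the two commute in cartesian squares. For a symmetric, locally closed
semi-algebraic set $Z\subset\CC^d$, let $Q[Z]\subset Q_d$ be the set of quasimaps whose divisor lies in
$Z$. For $A\subset\CC$ put $Q_d(A):=Q[A^d]$ and $Q(A):=\coprod_dQ_d(A)$, and similarly for $\hQ$.

Let $\Lambda:=\CC[u,u^{-1}]$. Let $\cL$ be the local system of free $\Lambda$-modules of rank one on
$\CC^*$ whose monodromy is multiplication by $u$, for an orientation to be fixed in section
\ref{sec:Stokes}. Its pull-back by $e_d$ is also denoted by $\cL$.

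Call a space \emph{negligible} if its cohomology with compact supports vanishes. We shall meet two kinds
of such spaces:
\begin{enumerate}
\item[(N1)] differences $C\ssm C'$, where $C'\subset C$ are non-empty convex open subsets of a real
vector space;
\item[(N2)] spaces with a continuous map whose non-empty fibres are half-open intervals, possibly
unbounded.
\end{enumerate}
The hyperplanes $a_i=a_j$ cut $\RR^d$ into relatively open convex cones, which we call \emph{faces}. If
the hyperplanes $a_i=0$ are added, we speak of \emph{fine faces}.

\begin{lemma}\label{lem:vanish}
Suppose that $\{a\in\sigma: a+ib\in Z\}$ is negligible for every face $\sigma$ and every $b\in\RR^d$, or
that this holds with the roles of $a$ and $b$ exchanged. Then $H(Q[Z])=0$. If the hypothesis holds for
the fine faces, then $H(Q[Z]\cap\{e_d\ne0\};\cL)=0$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the pull-back of $R\pi_*\CC$ to $\CC^d$. Then $H_c^*(Q[Z])$ is the $S_d$-invariant
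part of $H_c^*(Z,\mathcal K)$. The convex set $\sigma+ib$ lies in one stratum, so $\mathcal K$ has
constant cohomology on it. Hence the direct image with proper supports of
$\mathcal K_{|Z\cap(\sigma+i\RR^d)}$ under $a+ib\mapsto b$ is zero. There are finitely many faces, so
$H^*_c(Z,\mathcal K)=0$. For the last statement, tensor $\mathcal K$ with the extension by zero of the
dual of $\cL$, and dualise over $\Lambda$.
\end{proof}

Only the stratification enters this proof. So the lemma may also be applied in another coordinate on a
simply connected region, such as $\log z$.

A \emph{box} is a set $I\times J\subset\RR^2=\CC$, where $I$ is a non-empty open interval, possibly
unbounded, and $J$ is a compact interval, possibly a point.

\begin{corollary}\label{cor:box}
Let $I\times J$ be a box.
\begin{enumerate}
\item Shrinking $I$ or enlarging $J$ induces an isomorphism on $H(Q(I\times J))$.
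\item $H\bigl(Q_d([c,\infty)\times J)\bigr)=0$ for all $d>0$ and $c\in\RR$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $I'\subset I$, the set $\sigma\cap(I^d\ssm I'^d)$ is of type (N1). For $c\in J$, the set
$\sigma\cap J^d\ssm\{(c,\ldots,c)\}$ is of type (N2), by radial projection from $(c,\ldots,c)$. The set
$\sigma\cap[c,\infty)^d$ is of type (N2), by projection along $(1,\ldots,1)$. Now use lemma
\ref{lem:vanish} and the long exact sequence of a closed subset.
\end{proof}

\begin{proposition}\label{prop:finite}
We have $H(Q_d(\RR))=0$ for $d>n$. The space $H(Q_n(\RR))$ is one-dimensional, lies in homological degree
$n$, and is supported on the connected component of $Q_n$ which contains $o$.
\end{proposition}

\begin{proof}
The set $Z=\{\re p_2\ge0\}\subset\CC^d$ is given by $|b|\le|a|$. For fixed $a$, the sets
$\{b\in\sigma:0<|b|\le|a|\}$ are of type (N2). Lemma \ref{lem:vanish} and Poincar\'e duality on $Q_d$ give
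\[
  H_k(Q_d(\RR))=H_k(Q[Z])=H^{2d-k}\bigl(Q_d,R\Gamma_{\{\re p_2\ge0\}}\CC\bigr).
\]
The complex on the right is constant along the orbits of the dilations $z\mapsto rz$, $r>0$. These
contract $\Sym^d\CC$ to $0$, and $\pi$ is proper. So we may restrict the complex to $\pi^{-1}(0)$ without
changing its hypercohomology. Its stalk is zero at a regular point of $p_2$, and is $\CC[-d]$ at a
non-degenerate critical point. The result follows from lemmas \ref{lem:chart} and \ref{lem:polar}.
\end{proof}

\subsection{Product, coproduct and antipode}

Corollary \ref{cor:box} holds for $\hQ=Q\times\Gamma$ as well. It identifies the spaces $H(\hQ(B))$, for
all boxes $B$, with one graded super vector space
\[
  \fH=\bigoplus_d\fH_d,\qquad \fH_d=H(\hQ_d(\RR)).
\]
Translations act trivially on $\fH$, by homotopy invariance. The rotation $z\mapsto-z$, which exchanges
the two framings, induces an involution $\rho$ of $\fH$. By proposition \ref{prop:finite}, $\fH$ has finite
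dimension, and
\[
  \sum_d\chi(\fH_d)u^d=|\Gamma|\,P(u),\qquad P(u)=1+\ldots+(-1)^nu^n .
\]

Let $B'$ and $B''$ be disjoint boxes which are open in $B$, with $B'$ on the left. Gluing the right framing
of one quasimap to the left framing of another gives a local homeomorphism
$\hQ(B')\times\hQ(B'')\to\hQ(B)$. Pull-back along it defines
\[
  \Delta:\fH\to\fH\otimes\fH .
\]
Next let $B_+$ and $B_-$ be disjoint boxes which are closed in $B$, with $B_+$ on top. Cutting identifies
$\hQ(B_+\sqcup B_-)$ with the open and closed subset
\begin{equation}\label{eq:match}
  \{(q',q''):g_-(q')=g_+(q'')\}\subset\hQ(B_+)\times\hQ(B_-).
\end{equation}
Restriction to this subset, followed by push-forward to $\hQ(B)$, defines
\[
  \mu:\fH\otimes\fH\to\fH .
\]
Both maps are compatible with the isomorphisms of corollary \ref{cor:box}, so they do not depend on the
boxes.

\begin{lemma}
$(\fH,\mu,\Delta)$ is a graded superbialgebra, and $\fH_0$ is the Hopf algebra of functions on $\Gamma$.
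\end{lemma}

\begin{proof}
Associativity and coassociativity follow by using three boxes. We have $\hQ_0=\Gamma$, and horizontal
gluing multiplies the elements $g_\pm$. Let $\delta_g$ be the class of the point $g\in\hQ_0$. Left
(resp.\ right) multiplication by $\delta_g$ is the projection onto the part where $g_+=g$
(resp.\ $g_-=g$). So $\sum_g\delta_g$ is a unit, the coefficient of $\delta_1$ is a counit $\varepsilon$,
and $\fH_0$ is as stated.

Now cut $B$ into two columns and two rows. Let $W$ be the space of quasimaps whose divisor lies in the four
small boxes, with left and right framings and a third framing between the columns. It is open and closed in
the product of the four spaces $\hQ$ of the small boxes. By base change, both $\Delta\circ\mu$ and
$(\mu\otimes\mu)\circ(\id\otimes\text{flip}\otimes\id)\circ(\Delta\otimes\Delta)$ are equal to the pull-back
from the two rows to $W$, followed by the push-forward to the two columns.
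\end{proof}

To find the antipode, we bend the real line around the origin. From now on let
\[
  N=[-1,\infty)\times[-1,1],\qquad U=\partial N,\qquad B=(0,\infty)\times[-1,1],\qquad
  B_\pm=(0,\infty)\pm i .
\]
Thus $U$ is closed in $N$, the box $B$ is open in $N$, and $U\cap B=B_+\sqcup B_-$. Define
\[
  \Sigma_u:H(Q(U))\longrightarrow H(Q(B))\otimes\Lambda
\]
as follows: restrict to $Q(B_+\sqcup B_-)$, multiply by $u^k$ on the part where $k$ points lie on $B_+$, and
push forward to $Q(B)$. Let $u^{\deg}$ denote multiplication by $u^d$ on $\fH_d$.

\begin{lemma}\label{lem:bend}
There is a linear map $\beta:\fH\to H(Q(U))$, preserving both gradings, such that
\[
  \mu\circ(u^{\deg}\rho\otimes\id)\circ\Delta=\kappa^*\circ\Sigma_u\circ\beta .
\]
\end{lemma}

\begin{proof}
Move the line $U_0=\RR-i$ to $U_1=U$ by an isotopy of the plane, in such a way that $U_s$ consists of the
fixed ray $B_-$, a compact arc, and an open ray $B_s$. The ray $B_s$ moves by Euclidean motions, turning
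clockwise through the angle $\pi$, and $B_1=B_+$. Let $\hQ(U_s)$ be the space of quasimaps with divisor on
$U_s$ and a framing at each end of $U_s$.

The isotopy preserves the strata of $\Sym^d\CC$. So the pull-back of $R\pi_*\CC$ to
$\Sym^dU_0\times[0,1]$ comes from the first factor (\cite[proposition 2.7.8]{KS}). It follows that the spaces
$H(\hQ(U_s))$ form a local system on $[0,1]$. Gluing along the compact arc gives local homeomorphisms
\[
  \gamma_s:\hQ(B_s)\times\hQ(B_-)\longrightarrow\hQ(U_s)
\]
which depend continuously on $s$. Hence $\gamma_s^*$ is a morphism of local systems. Its target is
trivialised by the Euclidean motions, the last of which is $z\mapsto-z$ up to a translation. Since
$\gamma_0^*=\Delta$, the parallel transport $\tau:\fH\to H(\hQ(U))$ satisfies
\[
  \gamma_1^*\circ\tau=(\rho\otimes\id)\circ\Delta .
\]

Both ends of $U$ point to the right. So $Q(U)$ is the open and closed subset of $\hQ(U)$ on which the two
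framings agree. Let $\beta$ be $\tau$ followed by restriction to this subset. Continuing the two framings
through the strip between $B_+$ and $B_-$, we see that $\gamma_1^{-1}(Q(U))$ is exactly the set
\eqref{eq:match}. On this set, $\gamma_1$ is the map which forgets the left framing. The formula now follows
from the definition of $\mu$, because $\kappa^*$ commutes with push-forward.
\end{proof}

\begin{theorem}\label{theo:Hopf}
Let $D\subset\CC^n$ be a reductive linear free divisor.
\begin{enumerate}
\item $\fH$ is a finite-dimensional graded Hopf superalgebra with antipode $\rho$.
\item $\fA=\bigoplus_dH^*_c(Q_d(\RR))$ is a connected graded Hopf algebra in the braided category of super
Yetter--Drinfeld modules over $\Gamma$. We have $\fA_d=0$ for $d>n$ and $\dim\fA_n=1$.
\item $u^nP(u^{-1})=(-1)^nP(u)$.
\item There is a class in $H_n(Q_n(U))$ whose image under $\Sigma_u$ is $P(u)$ times a generator of the line
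$H_n(Q_n(B))$.
\end{enumerate}
\end{theorem}

\begin{proof}
By base change, $\Sigma_1$ factors through $H(Q(N))$. This space vanishes in degrees $d>0$, by corollary
\ref{cor:box}. In degree zero, $\rho(\delta_g)=\delta_{g^{-1}}$. So lemma \ref{lem:bend} shows that $\rho$ is a
left inverse of the identity for convolution. The convolution algebra has finite dimension, so $\rho$ is an
antipode.

The dual $\fH^\vee=H_c^*(\hQ(\RR))$ is a graded Hopf superalgebra whose part of degree zero is the group algebra
$\CC\Gamma$. By Radford's theorem on Hopf algebras with a projection (\cite{Ra1}), the coinvariants of
$\fH^\vee\to\CC\Gamma$ form a Hopf algebra in Yetter--Drinfeld modules. These coinvariants are the classes
supported on $\{g_-=1\}\cong Q(\RR)$. Together with proposition \ref{prop:finite}, this proves the second
statement.

The covering of $o$ is trivial. By proposition \ref{prop:finite}, $\fH_n$ is therefore the sum of $|\Gamma|$
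lines, supported on the sets $\{g_+=g_-=g\}$. Let $\ft$ generate the line for $g=1$. Then
$\alpha\ft=\varepsilon(\alpha)\ft$ for all $\alpha\in\fH$. The component of $\Delta\ft$ in
$\fH_0\otimes\fH_n$ is $\sum_g\delta_g\otimes\ft_g$, where $\ft_g$ generates the line for $g^{-1}$. Let
$\lambda$ be the linear form on $\fH$ which vanishes in degrees below $n$ and satisfies $\lambda(\ft_g)=1$ for
all $g$. Write $\Delta\ft=\sum_i x_i\otimes y_i$, where $(x_i)$ is a homogeneous basis of $\fH$, with parities
$|x_i|$. Then
\[
  \sum_i\lambda(y_i)\,x_i=1 .
\]
In $\fH\otimes\fH$ we have
$1\otimes\alpha=\sum(\rho(\alpha_{(1)})\otimes1)\,\Delta(\alpha_{(2)})$, in Sweedler's notation. Multiplying by
$\Delta\ft$ gives $(1\otimes\alpha)\,\Delta\ft=(\rho(\alpha)\otimes1)\,\Delta\ft$. We apply $\lambda$ to the
second factor and obtain
\begin{equation}\label{eq:dualbasis}
  \rho(\alpha)=\sum_i(-1)^{|\alpha||x_i|}\lambda(\alpha y_i)\,x_i
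\end{equation}
for homogeneous $\alpha$. As $\rho$ is injective, $\lambda\circ\mu$ is a perfect pairing between $\fH_d$ and
$\fH_{n-d}$. It has the parity of $n$, and the third statement follows.

Finally, put $\alpha=\rho(x_i)$ in \eqref{eq:dualbasis} and use $\rho^2=\id$. Comparing the coefficients of
$x_i$ gives $\lambda(\rho(x_i)y_i)=(-1)^{|x_i|}$. Hence
\[
  \lambda\bigl(\mu(u^{\deg}\rho\otimes\id)\Delta\ft\bigr)=\sum_i(-1)^{|x_i|}u^{\deg x_i}=|\Gamma|\,P(u).
\]
By lemma \ref{lem:bend}, the left hand side is $\lambda\kappa^*\bigl(\Sigma_u(\beta\ft)\bigr)$. Here
$\lambda\kappa^*$ is a linear form on the line $H_n(Q_n(B))$ which does not depend on $u$. So the class
$\beta\ft$ has the property required in the last statement.
\end{proof}

\section{Monodromy and Stokes matrices}
\label{sec:Stokes}

Fix $\eta>0$. For $0<n|t|^{1/n}<\eta$, put
\[
  \mathbf H_t:=H_{n-1}\bigl(D_t,D_t\cap f^{-1}(\eta);\CC\bigr)
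\]
(ordinary relative homology). By (F3), the Lefschetz thimbles over a distinguished system of paths form a basis
of $\mathbf H_t$. Oscillating integrals identify $\mathbf H_t$ with the space of solutions of the Gau\ss-Manin
system of \cite[section 4]{GMS}. The matrix of the Seifert form in a distinguished basis is then the Stokes matrix
of this system (see \cite{Ph} and \cite{Du}), and hence of the Frobenius manifolds of \cite[section 5.1]{GMS}. It
is well defined up to signs and the action of the braid group. We write $T$ for the monodromy of $\mathbf H_t$
around $t=0$, with $\eta$ fixed.

\subsection{The monodromy at $t=0$}

Let $Y=\{e_n=0\}\subset Q_n$, and let $j$ be the inclusion of its complement. Consider the triangle
\[
  \cM_!:=j_!\cL\longrightarrow\cM_*:=Rj_*\cL\longrightarrow\cN\stackrel{+1}{\longrightarrow}
\]
of complexes of $\Lambda$-modules on $Q_n$. For any of its terms $\cM$, put
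\[
  \Phi^k(\cM):=H^k_{\{\re e_1\ge-n\}}(Q_n,\cM).
\]
We compute these modules in two ways, first in the chart $V$ and then from the position of the divisor.

\begin{lemma}\label{lem:local}
The cokernel of $\Phi^n(\cM_!)\to\Phi^n(\cM_*)$ is isomorphic to the dual of $\mathbf H_t$, with $u$ acting as the
transpose of $T$ or of $T^{-1}$.
\end{lemma}

\begin{proof}
All three complexes are constant along the orbits of the dilations. So we may replace the support by
$\{\re e_1\ge0\}$. As in the proof of proposition \ref{prop:finite}, $\Phi^*(\cM)$ is then the hypercohomology of
$R\Gamma_{\{\re e_1\ge0\}}\cM$ on $\pi^{-1}(0)$.

Let $q\ne o$ be a point of $\pi^{-1}(0)$. The flow of the vector field of lemma \ref{lem:polar} identifies $(Q_n,Y)$
near $q$ with the product of a pair and a disc, on which $e_1$ is the coordinate. The complex $\cM$ comes from the
first factor, so the stalk of $R\Gamma_{\{\re e_1\ge0\}}\cM$ at $q$ is zero. By lemma \ref{lem:chart}, it follows
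that
\[
  \Phi^k(\cM)=H^k\bigl(\mathbb B,\mathbb B\cap f^{-1}(-\eta);\iota^{-1}\cM\bigr),
\]
where $\mathbb B\subset V$ is a small ball around $0$ and $\eta$ is much smaller than its radius. Multiplication by
scalars on $V$ shows that $(\mathbf H_t,T)$ does not depend on the size or the sign of $\eta$.

The sheaf $\iota^{-1}\cM_!$ is constructible and has zero stalk at $0$. So $\Phi^{n+1}(\cM_!)$ is its $n$-th cohomology
on $\mathbb B\cap f^{-1}(-\eta)$. This is a Stein manifold of dimension $n-1$, and therefore $\Phi^{n+1}(\cM_!)=0$
(\cite[theorem 10.3.8]{KS}). Thus the cokernel in question is $\Phi^n(\cN)$.

On $\mathbb B$, the complex $\iota^{-1}\cN$ is the complex of nearby cycles $\psi_h\CC[-1]$, with $u$ acting as the
monodromy or its inverse (\cite{Br}). This reflects the fact that, for a local system $\mathcal V$ of finite rank on a
circle, the cohomology of $\mathcal V\otimes\cL$ is the stalk of $\mathcal V$, placed in degree one. Hence
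\[
  \Phi^n(\cN)=H^{n-1}\bigl(\mathbb B\cap D_t,\ \mathbb B\cap D_t\cap f^{-1}(-\eta)\bigr)
\]
for sufficiently small $t\ne0$. The form $f$ lies in the open orbit of $V^\vee$, so it is a generic linear form for $h$.
By L\^e's theorem (\cite{Le}), the Milnor fibre $\mathbb B\cap D_t$ is obtained from its hyperplane section by attaching
one thimble for each critical point of $f_{|D_t}$. These thimbles also form a basis of $\mathbf H_t$. So the inclusion of
$\mathbb B\cap D_t$ in $D_t$ induces an isomorphism of relative homology, which commutes with the monodromy.
\end{proof}

\begin{lemma}\label{lem:global}
We have $\Phi^n(\cM_*)\cong\Lambda$, and the image of $\Phi^n(\cM_!)$ contains $P(u)$.
\end{lemma}

\begin{proof}
For closed $Z\subset\CC^n$, write $K(Z):=H_n(Q[Z]\ssm Y;\cL)$. Let $Z_1=\{\re e_1\ge-n\}$. By Poincar\'e duality,
$\Phi^n(\cM_*)=K(Z_1)$. Let $\Pi$ be the closed right half-plane. We claim that each of the inclusions
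\[
  [0,\infty)^n\subset[-1,\infty)^n\subset N^n,\qquad [0,\infty)^n\subset\Pi^n\subset Z_1
\]
induces an isomorphism on $K$.

For the first and the last, the difference meets $\sigma+ib$, with $\sigma$ a fine face, only if some coordinate is
negative on $\sigma$. The slice is then empty or equal to $\sigma\cap\{\ell\ge-1\}$, where $\ell$ is the smallest
coordinate in the first case and the mean of the coordinates in the last. In both cases $\ell$ is linear on $\sigma$ and
takes a negative value there. So the slice is of type (N1). For the second inclusion, the slices in the imaginary direction
are of type (N2), by radial projection. Lemma \ref{lem:vanish} settles these three cases. The third inclusion is covered by
corollary \ref{cor:box} in the coordinate $\log z$, in which $\Pi\ssm\{0\}$ is a box.

It follows that $K(N^n)\to K(Z_1)$ is an isomorphism. So is the restriction
\[
  K(N^n)\longrightarrow H_n(Q_n(B);\cL)=H_n(Q_n(B))\otimes\Lambda\cong\Lambda ,
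\]
because its composition with $K([0,\infty)^n)\to K(N^n)$ is an isomorphism by corollary \ref{cor:box}. Here $\cL$ is
trivialised on $Q_n(B)$ by the principal branch of the logarithm.

The set $Q_n(U)$ is closed in $Q_n$, contained in $Q[N^n]$ and disjoint from $Y$. So the map from
$H_n(Q_n(U);\cL)$ to $\Phi^n(\cM_*)$ factors through $\Phi^n(\cM_!)$. Trivialise $\cL$ on $Q_n(U)$ by the branch of the
logarithm on $U$ which is principal on $B_-$. On $B_+$ this branch differs from the principal one by $-2\pi i$. We orient
the monodromy of $\cL$ so that the two trivialisations differ by $u^k$ where $k$ points lie on $B_+$. Then the map from
$H_n(Q_n(U))$ to $H_n(Q_n(B))\otimes\Lambda$ is $\Sigma_u$, and we conclude by the last statement of theorem
\ref{theo:Hopf}.
\end{proof}

Comparing the two lemmas gives our main result. Let $b(s)$ be the $b$-function of $h$, defined by
$h^*(\partial)h^{s+1}=b(s)h^s$, and let $-\nu_1,\ldots,-\nu_n$ be its roots.

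\begin{theorem}\label{theo:monodromy}
For every reductive linear free divisor, $T$ has a cyclic vector, and
\[
  \det(1-uT)=\prod_{k=1}^n\bigl(1-e^{2\pi i\nu_k}u\bigr)=\sum_{d=0}^n\chi(\fA_d)\,u^d
  =\Bigl(\sum_{d\ge0}\chi(Q_d)\,u^d\Bigr)^{-1}.
\]
\end{theorem}

\begin{proof}
By lemmas \ref{lem:local} and \ref{lem:global}, the dual of $\mathbf H_t$ is a quotient of $\Lambda/(P)$. Both spaces have
dimension $n$, so they are isomorphic. Thus $T$ has a cyclic vector, and the characteristic polynomial of $T$ or of $T^{-1}$
is $\pm P$. The symmetry of $P$ in theorem \ref{theo:Hopf} gives $\det(1-uT)=P(u)$ in either case.

Sevenheck proves in \cite{Se1} that the roots of $b$ are, up to an integer shift, the residue eigenvalues at $t=0$ of a
logarithmic extension of the Gau\ss-Manin system. The eigenvalues of $T$ are stable under inversion, so this gives the first
equality.

For the last one, partition $Q_d$ according to the numbers $d_1,\ldots,d_k>0$ of points of the divisor on successive
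horizontal lines. By cutting, the corresponding piece is homeomorphic to
\[
  \{b_1>\ldots>b_k\}\times Q_{d_1}(\RR)\times\ldots\times Q_{d_k}(\RR).
\]
The Euler characteristic with compact supports is additive, and for the complex algebraic space $Q_d$ it is the ordinary
one. Hence $\sum_d\chi(Q_d)u^d=\sum_k(-1)^k(P-1)^k=1/P$.
\end{proof}

\subsection{The Stokes matrix}

The step from the monodromy to the Stokes matrix uses the cyclic symmetry of the critical values, as in the cases of
projective and weighted projective spaces (\cite{Gu}, \cite{TU}). For $d<0$ we put $Q_d=\emptyset$ and $\fA_d=0$.

\begin{theorem}\label{theo:Stokes}
Let $D\subset\CC^n$ be a reductive linear free divisor, let $f$ be a linear form outside $D^\vee$, and let $t\ne0$. In a
suitable distinguished basis, the Stokes matrix of $f_{|D_t}$ and its inverse are
\[
  S=\bigl(\chi(Q_{j-i})\bigr)_{0\le i,j<n},\qquad S^{-1}=\bigl(\chi(\fA_{j-i})\bigr)_{0\le i,j<n}.
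\]
\end{theorem}

\begin{proof}
By parallel transport we may suppose that $t>0$. Put $c=nt^{1/n}$. Let $L_0$ be the thimble over the segment $[c,\eta]$, and
put $L_k=T^kL_0$ for $k\in\ZZ$. One turn of $t$ rotates the critical values by $2\pi/n$. So $L_k$ is a thimble over the spiral
\[
  r\longmapsto r\exp\Bigl(\frac{2\pi ik}{n}\cdot\frac{\eta-r}{\eta-c}\Bigr),\qquad c\le r\le\eta .
\]
The spirals with $0\le k<n$ meet only at $\eta$, so they form a distinguished system. We normalise the sign of the Seifert
form and the order of its arguments so that its matrix in the basis $L_0,\ldots,L_{n-1}$ is upper unitriangular.

The Seifert form is invariant under $T$. Hence $\langle L_i,L_j\rangle=s_{j-i}$ for a sequence $(s_d)_{d\in\ZZ}$ with $s_0=1$ and
$s_{-1}=\ldots=s_{1-n}=0$. By theorem \ref{theo:monodromy} and the Cayley--Hamilton theorem,
$\sum_{k=0}^n\chi(\fA_k)\,s_{d-k}=0$ for all $d$. For $d\ge1$, the terms with negative index vanish. Therefore
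$P(u)\sum_{d\ge0}s_du^d=1$, which gives both formulas.
\end{proof}

\begin{remark}\label{rem:mirror}
Consider the graded category with objects $E_0,\ldots,E_{n-1}$, morphisms $\Hom^*(E_i,E_j)=\fA_{j-i}$, and composition given by the
product of $\fA$. Let $\mathscr T_D$ be its perfect derived category. The $E_i$ form a full exceptional collection with Euler
matrix $S^{-1}$, and the dual collection has Euler matrix $S$. So $\mathscr T_D$ is related to the Frobenius manifold of $D$ in
the way that Dubrovin's conjecture prescribes for Stokes matrices. When $\fA$ is an exterior algebra on $n$ generators of degree
one, this is Beilinson's description of the derived category of $\PP^{n-1}$.
\end{remark}

\section{Nichols algebras and examples}
\label{sec:examples}

By translation, $Q_1=\CC\times X$, where $X=\pi^{-1}(0)$ is a finite set. Its elements are represented by arcs transverse to $D$.
The group $\Gamma$ acts on $X$ by changing the framing, and the monodromy of the covering defines an equivariant map
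$\partial:X\to\Gamma$. The space $\fA_1=\CC X$ is odd. In $\fH^\vee$, the coproduct of $a\in X$ is
$a\otimes1+\partial(a)\otimes a$. So the braiding of $\fA_1$ is
\[
  a\otimes b\longmapsto-\,\partial(a)b\otimes a\qquad(a,b\in X).
\]
For a Yetter--Drinfeld module $W$ we denote its Nichols algebra by $\fB(W)$. It is a quotient of every connected graded Hopf
algebra which is generated by $W$ in degree one.

\begin{corollary}\label{cor:Nichols}
Let $W\subset\CC X$ be a Yetter--Drinfeld submodule. Then $\fB(W)$ is finite-dimensional, and $\fB(W)_d=0$ for $d>n$. If
$\fB(W)_n\ne0$, then $\fA=\fB(W)$ and
\[
  \det(1-uT)=\sum_d\dim\fB(W)_d\,(-u)^d .
\]
\end{corollary}

\begin{proof}
The subalgebra $\fA'\subset\fA$ generated by $W$ is a Hopf subalgebra, and it maps onto $\fB(W)$. So the first statement follows
from theorem \ref{theo:Hopf}.

A finite-dimensional connected graded braided Hopf algebra satisfies Poincar\'e duality: its product pairs complementary degrees
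perfectly (\cite{AG}). We apply this to $\fA$ and to its dual. Suppose that $\fB(W)_n\ne0$. Then $\fA'$ contains $\fA_n$. The
coproduct of a generator of $\fA_n$ is a tensor of full rank in $\fA\otimes\fA$, and it lies in $\fA'\otimes\fA'$. Hence
$\fA'=\fA$. Every non-zero graded ideal of $\fA$ contains $\fA_n$, so the map $\fA\to\fB(W)$ is injective. Finally, $\fA_d$ now
has the parity of $d$, and the formula follows from theorem \ref{theo:monodromy}.
\end{proof}

\medskip
\textbf{The case of a trivial stabiliser:} If $\Gamma=1$, then $\fA$ is a connected Hopf superalgebra. Its associated graded
algebra for the powers of the augmentation ideal is generated by primitive elements. By \cite{MM} it is the enveloping algebra of a
Lie superalgebra, which must be purely odd since the dimension is finite. So $P(u)=\prod(1-u^{w_i})$ with $\sum w_i=n$. Thus $S$ is
the Euler matrix of $\mathcal O,\ldots,\mathcal O(n-1)$ on the weighted projective space $\PP(w)$.

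This applies to the quiver discriminants of \cite[section 2.1]{GMS}. For the normal crossing divisor, $Q_d$ is a disjoint union of
$\binom{n+d-1}{d}$ affine spaces, and we recover the result of \cite{Gu}. The residue eigenvalues computed in \cite[section 6]{GMS}
correspond to $w=(1,1,1,3)$ for the star quiver $\star_3$, and to five weights $1$, four weights $3$ and one weight $5$ for $E_6$.

\medskip
\textbf{An orthogonal series:} Let $m\ge3$ be odd. Let $G=\Gl_1\times\ldots\times\Gl_{m-1}\times\SO_m$ act on
\[
  V=\bigoplus_{j=1}^{m-1}\Hom(\CC^j,\CC^{j+1}),\qquad n=\dim V=\dim G=(m^3-m)/3 .
\]
Outside a subset of codimension two, $V$ is a principal $\prod\Gl_j$-bundle over the variety of complete flags $F_\bullet$ in $\CC^m$.
The stabiliser of the standard flag is the finite group $\Gamma$ of diagonal matrices
$\mathrm{diag}(\epsilon_1,\ldots,\epsilon_m)$ in $\SO_m$. So there is an open orbit.

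Let $h_j$ be the Gram determinant of the composite map $\CC^j\to\CC^m$. It is pulled back from a quadric section of a Grassmannian.
This section is reduced and irreducible, because $\bigwedge^j\CC^m$ has no $\SO_m$-invariant line. The product
$h=h_1\cdots h_{m-1}$ and the determinant of $\fg\to V$ have the same character, namely $\prod_j\det_j^{-2}$. So they are
proportional, and by Saito's criterion $h$ defines a reductive linear free divisor with group $G$.

Let $v_1,\ldots,v_m$ be the standard basis, fix $j$, and put $w_\pm=v_j\pm iv_{j+1}$. Move the standard flag by setting
$F_j(z)=F_{j-1}+\CC(w_++zw_-)$. This is a quasimap of degree one. It is obtained from the standard flag by the element $g(z)$ which
multiplies $w_\pm$ by $z^{\mp1/2}$. Its monodromy $\gamma_j$ therefore changes the signs of $v_j$ and $v_{j+1}$. An element
$\gamma\in\Gamma$ extends to an automorphism of the quasimap if and only if $g(z)\gamma g(z)^{-1}$ is holomorphic. This happens
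exactly when $\gamma$ is in the kernel of $\alpha_j=\epsilon_j\epsilon_{j+1}$.

Hence $\CC X$ contains vectors $a_j^0$ and $a_j^1$ of degree $\gamma_j$, on which $\Gamma$ acts by the characters $1$ and $\alpha_j$.
Let $W$ be their span. We have $\alpha_k(\gamma_j)=-1$ if and only if $|j-k|=1$. So each $a^r_j$ has self-braiding $-1$. The square of
the braiding on $a_j^r\otimes a_k^s$ is $-1$ if $|j-k|=1$ and $r\ne s$, and is $1$ otherwise. This is the Cartan type
$A_{m-1}\times A_{m-1}$ with parameter $-1$. Its Nichols algebra has a Poincar\'e--Birkhoff--Witt basis with one generator of square
zero for each positive root (\cite{AD}). The top degree is $2\sum_kk(m-k)=n$. By corollary \ref{cor:Nichols}, $\fA=\fB(W)$ and
\[
  \det(1-uT)=\prod_{k=1}^{m-1}\bigl(1+(-u)^k\bigr)^{2(m-k)} .
\]
This polynomial vanishes at $i$ but not at $-1$, so it is never of the form $\prod(1-u^{w_i})$.

\medskip
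\textbf{The cases $S_3$, $S_4$ and $S_5$:} The three spaces in the table below appear in the classification \cite{SK}. In each of them
the discriminant is irreducible of degree $n=\dim G$, so it is a reductive linear free divisor. We have $\Gamma=S_m$. The quasimaps
with reduced divisor are the simply branched covers of degree $m$ (\cite{Ch}), so $X$ is the set of transpositions. Corollary
\ref{cor:Nichols} shows, without any computation, that $\fB_m=\fB(\CC X)$ is finite-dimensional and vanishes above degree $n$.

The Hilbert series of $\fB_m$ is known. It is that of the Fomin--Kirillov algebra (see \cite{FK}, \cite{GHV} and \cite{Ve}), and we
list it with the notation $[k]=1+u+\ldots+u^{k-1}$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
m & V & n & \textbf{Hilbert series of }\fB_m\\ \hline
3 & \Sym^3\CC^2 & 4 & [2]^2[3]\\ \hline
4 & \CC^2\otimes\Sym^2\CC^3 & 12 & [2]^2[3]^2[4]^2\\ \hline
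5 & \CC^4\otimes\bigwedge^2\CC^5 & 40 & [4]^4[5]^2[6]^4
\end{array}
\]
The bound $n$ is attained in each case, so $\fA=\fB_m$. By theorem \ref{theo:monodromy}, the Hilbert series of $\fB_m$ is
$\prod_k(1+e^{2\pi i\nu_k}u)$. Its cyclotomic factors thus record the roots of the $b$-function of the discriminant. For the
discriminant of binary cubics we get $P(u)=1-3u+4u^2-3u^3+u^4$ and
\[
  S=\begin{pmatrix}1&3&5&6\\0&1&3&5\\0&0&1&3\\0&0&0&1\end{pmatrix}.
\]
The eigenvalues of $T^4$ are $1,1,e^{\pm2\pi i/3}$. This agrees with the spectrum $(\frac23,1,2,\frac73)$ found in
\cite[section 6]{GMS}.

\bigskip
We close with two questions. Theorem \ref{theo:Stokes} identifies Euler forms, and we have not proved an equivalence of categories.
One may ask whether the Fukaya--Seidel category of $f_{|D_t}$ is equivalent to the category $\mathscr T_D$ of remark \ref{rem:mirror}.
Secondly, reductivity was used for (F2) and for the properness of $\pi$. The Frobenius manifolds of \cite{GMS} also exist for some
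non-reductive divisors, and we do not know what replaces $\fA$ for those.

\end{document}
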